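\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\G{\mathcal{G}}
\newcommand\V{\mathcal{V}}
\newcommand\dd{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[A Remez inequality on planar networks]{Remez inequality and propagation of smallness from sets of positive density for harmonic functions on planar networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study harmonic functions on planar graphs of bounded geometry, with conductances that are bounded above and below but otherwise arbitrary. We prove that smallness propagates from every set of vertices of positive density $\delta$. The H\"older exponent is of order $1/\log(2/\delta)$ and the remainder is exponentially small in the inverse mesh size. Both orders are optimal. The result follows from a Remez-type bound for sublevel sets, which also gives a power-saving bound for the number of nodal vertices. No periodicity, regularity or randomness of the network is assumed. The proof rests on an additivity property for the valence of the rectangle diagram of a harmonic function.
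\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be a connected graph drawn in the plane, with faces of diameter at most $h$, whose edges carry conductances $\tau_e>0$. We consider the discrete elliptic equation
\begin{equation}\label{eq:H}\tag{H}
\sum_{e=xy}\tau_e\,\bigl(u(y)-u(x)\bigr)=0
\end{equation}
at all vertices $x$ of a disc. The sum runs over the edges incident to $x$, and the unknown $u$ is real-valued.

This equation governs potentials in resistor networks and harmonic functions of reversible random walks. It also arises from two-point finite volume discretizations \cite{EGH} of diffusion equations. In heterogeneous media or on unstructured meshes, the conductances vary from one edge to the next with no pattern.

We are interested in \emph{propagation of smallness}: if a bounded solution is small on a set $E$, how small must it be elsewhere? In the continuum, the case of an arbitrary set of positive measure is a problem going back to Landis. For Lipschitz coefficients it was solved by Logunov and Malinnikova \cite{LM}, in the form of a Remez inequality in which the doubling index plays the role of the degree. In the plane, quasiconformal factorization allows one to treat measurable coefficients, see \cite{AE} for discs and \cite{Zhu} for general sets.

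On a graph, a nonzero solution may vanish on a large disc, so every such estimate needs a remainder depending on $h$. Three-ball inequalities with exponentially small remainder were proved on $\Z^d$ with unit conductances in \cite{GM,LiM}. Discrete Carleman estimates extend them to Schr\"odinger operators on $\Z^d$ and on some periodic graphs \cite{FRRS,BFJ}, and a transfer of continuous Carleman estimates, valid for parameters up to order $h^{-4/5}$, is developed in \cite{LW}. For periodic equations in the continuum, large-scale estimates are given in \cite{AKS}.

Much less is known when $E$ is not a disc. Buhovsky, Logunov, Malinnikova and Sodin \cite[Theorem 3.1]{BLMS} proved propagation from a fixed proportion of a square in $\Z^2$ with unit conductances. Bou-Rabee, Cooperman and Ganguly \cite[Appendix A]{BCG} obtained it on periodic planar graphs with periodic conductances, for sets of density close to one. Both proofs approximate $u$ by polynomials. They use that translates of a solution are solutions, and it is only for this estimate that \cite{BCG} needs periodic conductances. To our knowledge, propagation from sets of small positive density has remained open without periodicity, even on $\Z^2$.

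We settle this question for all uniformly elliptic planar networks of bounded geometry, and for every positive density. Our approach combines several classical ideas. We represent $u$ and its conjugate by a system of rectangles, as in the theory of square tilings \cite{BSST,BS,Ken}. We use a doubly logarithmic energy estimate modelled on those for mappings of finite distortion \cite{MV}, the length--area method for multivalent functions \cite{Hay}, and the growth argument of Landis for narrow domains \cite{Lan}. Planarity of level sets is also central in \cite{NPS,BCG}. The main new ingredient is Proposition~\ref{pr:add}, a substitute for the Riemann--Hurwitz formula. It shows that the regions where $u$ oscillates quickly share a single budget, proportional to the doubling index.

Section~\ref{sec:frame} describes the networks and states our main results, Theorems~\ref{th:remez} and~\ref{th:prop}. Section~\ref{sec:tools} collects elliptic estimates and properties of the rectangles. The valence estimate is proved in Section~\ref{sec:val}, and the theorems are deduced from it in Section~\ref{sec:proof}. Section~\ref{sec:ex} gives examples showing in which respects they are sharp.

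The letters $c$ and $C$ denote positive constants that depend only on the parameter $\Lambda$ of Assumption~\ref{as:net} and may change from line to line. We write $z$ for points of the plane containing the graph, and $w$ for points of the complex plane containing the rectangles.

\section{Discrete framework and main results}\label{sec:frame}

\subsection{Planar networks}
Let $\G$ be a connected graph without loops, embedded in the plane with simple polygonal edges, and let $\V$ be its vertex set. The following hypothesis is in force throughout.

\begin{assumption}\label{as:net}
There are $h>0$ and $\Lambda\geq1$ such that every face has diameter at most $h$, every disc of radius $h$ meets at most $\Lambda$ edges, and $\Lambda^{-1}\leq\tau_e\leq\Lambda$ for every edge $e$.
\end{assumption}

This covers $\Z^2$ and all periodic planar graphs with arbitrary uniformly elliptic conductances. It also covers two-point schemes on quasi-uniform regular meshes whose transmissibilities are bounded above and below. The \emph{dual network} has the faces as sites, two faces being joined across each common edge $e$ with conductance $1/\tau_e$.

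We write $B(z,r)$ for open discs and set $B_r=B(0,r)$. A function $u:\V\to\mathbb R$ is \emph{harmonic} in a disc if \eqref{eq:H} holds at each vertex of the disc. It is \emph{subharmonic} if the left-hand side is nonnegative there. We put
\[
M(z,r)=\max_{\V\cap B(z,r)}|u|,\qquad M(r)=M(0,r).
\]
A vertex $x$ is \emph{nodal} if $u(x)u(y)\leq0$ for some neighbor $y$.

Thickening $\G$ slightly, we tile the plane by closed topological discs of diameter at most $2h$. There is a \emph{vertex disc} around each vertex, a quadrilateral \emph{band} along each edge, and a \emph{face disc} inside each face. The two ends of a band lie on vertex discs and its two other sides lie on face discs. Each face is located at a fixed point of its face disc.

\subsection{The rectangle map}
Let $u$ be harmonic in $B_{4R}$, with $R/h$ large. The total current leaving a set of vertices of this disc is zero. Hence there is a \emph{conjugate} function $v$, defined on the faces meeting $B_{4R-3h}$ and unique up to a constant, such that
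\begin{equation}\label{eq:CR}
v(f^+)-v(f^-)=\tau_e\bigl(u(y)-u(x)\bigr)
\end{equation}
for each edge $e$ meeting that disc. Here $e$ is oriented from $x$ to $y$, with left face $f^+$ and right face $f^-$. The function $v$ is harmonic for the dual network in $B_{4R-10h}$.

We assemble $u$ and $v$ into a continuous map $F:B_{3.8R}\to\C$. On the arcs where the disc of a vertex $x$ touches the disc of a face $f$, we set $F=u(x)+iv(f)$. This defines $F$ at the corners of every band. We identify the band of $e$ with a unit square and extend $F$ affinely. Its image is the closed rectangle $S_e$ with horizontal projection between $u(x)$ and $u(y)$, and vertical projection between $v(f^-)$ and $v(f^+)$. By \eqref{eq:CR}, either $S_e$ is a point, or it has aspect ratio at most $\Lambda$ and $F$ is an orientation-preserving homeomorphism from the band onto $S_e$.

Finally, we view each vertex disc and each face disc as a cone over its boundary. We give the apex the value of $F$ at one of the band corners on that boundary, and extend $F$ affinely along rays. Then $\Re F=u(x)$ on the disc of $x$ and $\Im F=v(f)$ on the disc of $f$. Moreover, $F$ is piecewise affine for a topological triangulation whose nodes all have images of the form $u(x)+iv(f)$.

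\subsection{Main results}
For $R\geq h$ and $u$ harmonic in $B_{4R}$ with $M(2R)>0$, we define the number of mesh steps and the doubling index by
\[
N=\frac Rh,\qquad K=1+\log\frac{M(4R)}{M(2R)}.
\]
Our first result bounds the sublevel sets and the nodal set of $u$.

\begin{theorem}\label{th:remez}
There exist $c,C,\beta>0$, depending only on $\Lambda$, such that for all such $R$ and $u$ and all $t\geq0$,
\[
\#\bigl\{x\in\V\cap B_R:\ |u(x)|\leq e^{-t}M(4R)\text{ or $x$ is nodal}\bigr\}\leq C\Bigl(e^{-ct/K}+\Bigl(\frac KN\Bigr)^{\beta}\Bigr)N^2 .
\]
\end{theorem}

The first term has the same form as in the continuum \cite{LM}. The second one accounts for the mesh. Letting $t\to\infty$ shows that $B_R$ contains at most $CK^\beta N^{2-\beta}$ nodal vertices. Our second result is the propagation of smallness.

\begin{theorem}\label{th:prop}
There exist $c,C,\gamma>0$, depending only on $\Lambda$, with the following property. Let $R\geq h$ and $\delta\in(0,1]$, and let $E\subset\V\cap B_R$ satisfy $\#E\geq\delta N^2$. Then every $u$ harmonic in $B_{4R}$ satisfies
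\begin{equation}\label{eq:prop}
M(2R)\leq C\Bigl(\max_E|u|\Bigr)^{\alpha}M(4R)^{1-\alpha}+Ce^{-c\delta^\gamma N}M(4R),\qquad \alpha=\frac{c}{\log(2/\delta)} .
\end{equation}
Moreover, if $M(2R)>0$ and $K\leq c\delta^\gamma N$, then
\begin{equation}\label{eq:remez}
M(4R)\leq(2/\delta)^{CK}\max_E|u| .
\end{equation}
\end{theorem}

For fixed $\delta$, the Remez inequality \eqref{eq:remez} thus holds for doubling indices up to a constant multiple of $1/h$. This range cannot be enlarged, even on $\Z^2$ with unit conductances. We do not determine the best values of $\beta$ and $\gamma$.

\section{Discrete function theory}\label{sec:tools}

By scaling, we take $h=1$ and $N=R$ until the end of Section~\ref{sec:proof}. A disc of radius $r\geq1$ then meets at most $Cr^2$ vertices, edges and faces.

\subsection{Elliptic estimates}
We first recall standard interior estimates.

\begin{lemma}\label{le:ell}
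There exist $\sigma>0$ and $A\geq1$, depending only on $\Lambda$, such that the following holds for $r\geq C$.
\begin{enumerate}
\item[(i)] If $g\geq0$ is subharmonic in $B(z,r)$, on $\G$ or on its dual, and $z$ is a site, then $g(z)^2\leq Cr^{-2}\sum_{B(z,r)}g^2$.
\item[(ii)] If $u$ is harmonic in $B(z,r)$ and $1\leq\rho\leq r$, then $\osc_{B(z,\rho)}u\leq C(\rho/r)^\sigma M(z,r)$.
\item[(iii)] If $u$ is harmonic in $B_{4R}$, $z\in B_R$ and $r\leq R$, or if $z=0$ and $r=4R$, then $|F-iv(f)|\leq A\,M(z,r)$ on $B(z,0.9r)$, for every face $f$ located in this disc.
\end{enumerate}
\end{lemma}

\begin{proof}
Following the faces met by a segment, one sees that $\G$ and its dual are quasi-isometric to $\Z^2$. They have bounded degree and uniformly elliptic conductances, so they satisfy volume doubling and the Poincar\'e inequality \cite{CSC}. Under these conditions, (i) is Moser's mean value inequality and (ii) is the H\"older estimate following from the Harnack inequality, see \cite{Del97,Del99,CG}.

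For (iii), the Caccioppoli inequality bounds the Dirichlet energy of $u$ in $B(z,0.98r)$ by $CM(z,r)^2$. By \eqref{eq:CR}, the energies of $u$ and $v$ agree edge by edge. The Poincar\'e inequality and (i), applied to $|v-\mathrm{const}|$ on a bounded number of overlapping discs, then bound the oscillation of $v$ on $B(z,0.95r)$ by $CM(z,r)$.
\end{proof}

We also use the maximum principle in the following form. If $x\in\V\cap B_{4R}$ and $u(x)\neq b$, there is a path from $x$ to the exterior of $B_{4R}$ along which $u-b$ keeps its sign and $|u-b|\geq|u(x)-b|$. We call the union of its vertex discs and bands an \emph{ascending set} from $x$. It is connected, and $|\Re F-b|\geq|u(x)-b|$ on it wherever $F$ is defined.

\subsection{Fibers and level curves}
A point $w\in\C$ is \emph{regular} if $\Re w$ is not a value of $u$ on $\V\cap B_{4R}$ and $\Im w$ is not a value of $v$. We use the same word for each of its two coordinates.

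\begin{lemma}\label{le:top}
The following holds in $B_{3.6R}$.
\begin{enumerate}
\item[(i)] Every point $z$ is joined to a point of a band by a path of diameter at most $2$ on which $F$ is constant.
\item[(ii)] For a regular height $y$, the set $\{\Im F=y\}$ is a disjoint union of simple curves, which avoid the face discs. They can be oriented so that $\Re F$ is nondecreasing along them and strictly increasing inside bands. A curve that meets a band leaves $B_{3.5R}$ in both directions.
\end{enumerate}
Statement \textup{(ii)} also holds with $\Re F$ and $\Im F$ exchanged, and with vertex discs in place of face discs.
\end{lemma}

\begin{proof}
(i) On a vertex disc or a face disc, the nonconstant coordinate of $F$ has the form $b_0+\rho\,(b(\theta)-b_0)$, where $0\leq\rho\leq1$ and $b(\theta_0)=b_0$ for some $\theta_0$. If its value $y$ at $z$ equals $b_0$, we follow a ray on which it is constant. Otherwise, we move $\theta$ towards $\theta_0$ until $b(\theta)=y$, keeping $\rho=(y-b_0)/(b(\theta)-b_0)$. In both cases we reach the boundary of the disc. This boundary consists of sides of bands and of arcs on which $F$ is constant and which end on bands.

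(ii) The level $y$ is not attained at a node of the triangulation, so the level set is a one-dimensional manifold. We orient it with $\{\Im F>y\}$ on the left. Then $\Re F$ increases strictly inside bands, since $F$ preserves orientation there, and it is constant in vertex discs. A curve meeting a band is therefore not closed. It crosses each triangle at most once, so it must leave $B_{3.5R}$. The last statement is proved in the same way.
\end{proof}

We call these curves \emph{horizontal} and \emph{vertical} respectively. Note that the preimages of a regular point lie in the interiors of bands.

\subsection{A length--area estimate}
Fix $w_0\in\C$ and a function $\psi(w)=\mathrm{const}-\log|w-w_0|$. For a bounded interval $I$, let $I^+$ be its closed $1$-neighborhood, and set
\[
\mu_e(I)=\int_{S_e\cap\psi^{-1}(I^+)}\frac{\dd A(w)}{|w-w_0|^2},
\]
where $\dd A$ is the area measure. We put $\mu_e(\emptyset)=0$.

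\begin{lemma}\label{le:rect}
For every edge $e$, we have $|\psi(S_e)\cap I|\leq C\bigl(\mu_e(I)^{1/2}+\mu_e(I)\bigr)$.
\end{lemma}

\begin{proof}
Suppose that the interval $\psi(S_e)\cap I$ has length $\lambda>0$. Then there is $\rho>0$ such that $S_e$ contains points at every distance $\rho e^{-s}$ from $w_0$, $0\leq s\leq\lambda$, with levels in $\overline I$. Since the aspect ratio is bounded, both sides of $S_e$ have length at least $c\rho\min(1,\lambda)$.

For $n=0,\dots,\lfloor\lambda\rfloor$, take such a point at distance $\rho e^{-n}$, and consider the disc around it of radius $c'\rho e^{-n}\min(1,\lambda)$. If $c'$ is small, these discs are disjoint, they lie in $\psi^{-1}(I^+)$, and a quarter of each lies in $S_e$. Each contributes at least $c\min(1,\lambda)^2$ to $\mu_e(I)$. Hence $\mu_e(I)\geq c\min(\lambda^2,\lambda)$.
\end{proof}

A \emph{probe at scale $r\geq1$} is a random connected set, contained in a fixed disc of radius $Cr$, which passes within distance $4$ of any given point with probability at most $C/r$. Our probes are unions of circles and horizontal segments whose radii and heights are uniformly distributed in intervals of length comparable to $r$. An edge is \emph{near} a set if its band lies within distance $2$ of it.

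\begin{lemma}\label{le:probe}
Let $\Gamma$ be a probe at scale $r$, let $I$ be an interval of length $\lambda$, and let $I_e\subset I$ be deterministic intervals. Suppose that, for each realization, $I$ is covered by the sets $\psi(S_e)\cap I_e$ with $e$ near $\Gamma$. Then
\[
\sum_e\mu_e(I_e)\geq c\lambda\min(\lambda,r),
\]
where the sum runs over the edges that can be near $\Gamma$.
\end{lemma}

\begin{proof}
There are at most $Cr^2$ such edges, and each is near $\Gamma$ with probability at most $C/r$. Taking expectations and using Lemma~\ref{le:rect} and the Cauchy--Schwarz inequality, we get
\[
\lambda\leq\frac Cr\sum_e|\psi(S_e)\cap I_e|\leq C\Bigl(\sum_e\mu_e(I_e)\Bigr)^{1/2}+\frac Cr\sum_e\mu_e(I_e).\qedhere
\]
\end{proof}

\section{Valence of the rectangle map}\label{sec:val}

In this section and the next one, we normalize $M(4R)=1$, so that $M(2R)=e^{1-K}$. We choose the constant in $v$ so that $|F|\leq A$ on $B_{3.6R}$. We also assume that
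\begin{equation}\label{eq:stand}
R\geq C_*K\qquad\text{and}\qquad\osc_{\V\cap B_{2R}}u\geq\tfrac12M(2R),
\end{equation}
where $C_*$ is a large constant depending only on $\Lambda$. The remaining cases will be immediate.

\subsection{Oscillation on large connected sets}
We start with an energy estimate that does not involve $K$.

\begin{lemma}\label{le:loglog}
Let $|w_0|\leq A$ and $\psi(w)=1+\log\bigl(2A/|w-w_0|\bigr)$. Then
\[
\sum_{e\subset B_{3.3R}}X_e\leq C,\qquad\text{where}\quad X_e=\int_{S_e}\frac{\dd A(w)}{|w-w_0|^2\psi(w)^2}.
\]
\end{lemma}

\begin{proof}
We have $\psi\geq1$ on all rectangles considered, so $X_e\leq2\pi$. Let $\theta=\arg(w-w_0)$. For $T>1$, consider the Lipschitz form
\[
\omega_T=\Bigl(\frac1\psi-\frac1T\Bigr)_+\dd\theta,\qquad\dd\omega_T=\mathbf 1_{\{\psi<T\}}\frac{\dd A}{|w-w_0|^2\psi^2}.
\]
We claim that for every side $s$ of $S_e$,
\begin{equation}\label{eq:trace}
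\Bigl|\int_s\omega_T\Bigr|\leq CX_e^{1/2}.
\end{equation}
We may assume that $d=\diam S_e>0$. Let $\rho=\max_{S_e}|w-w_0|$ and $k=\min_{S_e}\psi$, so that $d\leq2\rho$. Shrink $S_e$ by a factor $1/4$ towards its farthest corner from $w_0$. The resulting rectangle has area at least $cd^2$, and on it $\rho/2\leq|w-w_0|\leq\rho$ and $\psi\leq2k$. Thus $X_e\geq cd^2/(\rho k)^2$. On the other hand, $s$ is seen from $w_0$ under an angle at most $2d/\rho$ if $d\leq\rho/2$, and at most $\pi$ in any case. The left-hand side of \eqref{eq:trace} is therefore at most $2\pi d/(\rho k)$, which proves the claim.

Let $0\leq\eta\leq1$ be a $C/R$-Lipschitz function, equal to $1$ on $B_{3.3R}$ and to $0$ outside $B_{3.4R}$. Let $\eta_e$, $\eta_x$ and $\eta_f$ be its values at a point of the edge $e$, at the vertex $x$ and at the face $f$. Each side $s$ of $S_e$ is attached to a vertex or a face, which we denote by $o(s)$.

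With the boundary orientation of the rectangles, the sides attached to a given vertex form a closed path inside a vertical line. Those attached to a given face form a closed path inside a horizontal line. The integral of $\omega_T$ over such a path vanishes. Stokes' formula therefore gives
\[
\sum_e\eta_e^2\int_{S_e}\dd\omega_T=\sum_e\sum_{s\subset\partial S_e}\bigl(\eta_e^2-\eta_{o(s)}^2\bigr)\int_s\omega_T\leq\frac CR\sum_{e\subset B_{3.5R}}\Bigl(\eta_e+\frac1R\Bigr)X_e^{1/2}.
\]
Let $T\to\infty$ and put $X=\sum_e\eta_e^2X_e<\infty$. The last sum has at most $CR^2$ terms, so $X\leq CX^{1/2}+C$. Hence $X\leq C$.
\end{proof}

\begin{proposition}\label{pr:cont}
There exists $C_0$, depending only on $\Lambda$, such that every connected set $Y\subset B_{3R}$ with $\diam Y\geq R/10$ satisfies $\diam F(Y)\geq e^{-C_0K}$.
\end{proposition}

\begin{proof}
Take $z_0\in Y$ and $w_0=F(z_0)$, and define $\psi$ as in Lemma~\ref{le:loglog}. On $Y$ we have $\psi\circ F\geq T_2:=1+\log(2A/\diam F(Y))$. By \eqref{eq:stand}, some vertex of $B_{2R}$ satisfies $|u-\Re w_0|\geq M(2R)/4$. On an ascending set from this vertex, we have $\psi\circ F\leq T_1:=K+\log(8A)$.

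Let $\Gamma$ be the union of three curves:
\begin{itemize}
\item a circle centered at $z_0$, with radius uniform in $(R/60,R/30)$;
\item a circle centered at $0$, with radius uniform in $(3.1R,3.2R)$;
\item the horizontal segment going to the right from $z_0+(0,s)$ to $\partial B_{3.2R}$, with $s$ uniform in $(0,R/60)$.
\end{itemize}
This is a probe at scale $R$, and it meets both $Y$ and the ascending set. Thus $\psi\circ F$ takes all values of $(T_1,T_2)$ on $\Gamma$. By Lemma~\ref{le:top}(i), these values are taken on rectangles of edges near $\Gamma$.

Suppose that $T_1<T\leq R$ and $2T<T_2$. Lemma~\ref{le:probe}, with $I_e=I=[T,2T]$, gives $\sum_e\mu_e(I)\geq cT^2$. Since $I^+\subset[T/2,4T]$, the levels $T/2\leq\psi\leq4T$ contribute at least a fixed constant to the sum in Lemma~\ref{le:loglog}. For $T=8^jT_1$, $j\geq1$, these ranges of levels do not overlap. Hence there is $j\leq C$ for which $8^jT_1>R$ or $2\cdot8^jT_1\geq T_2$. The first case is excluded if $C_*$ is large, so $T_2\leq CK$.
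\end{proof}

\subsection{Channels between horizontal curves}
Let $\mathcal A=\{2R<|z|<3R\}$. Consider $P\geq2$ disjoint arcs of horizontal curves that cross $\mathcal A$ from one boundary circle to the other. They cut $\mathcal A$ into $P$ \emph{channels}, each bounded by two consecutive arcs. A channel is \emph{balanced} if its two arcs have the same height $\Im F$.

\begin{proposition}\label{pr:chan}
There are at most $CK$ balanced channels.
\end{proposition}

\begin{proof}
Let $q$ be their number, which we may assume to be large. A face disc contained in $\mathcal A$ meets none of the arcs, so it lies in a single channel. We choose a balanced channel $V$ containing at most $CR^2/q$ face discs, and let $y$ be the height of its sides. Define
\[
g(f)=|v(f)-y|\quad\text{if the disc of $f$ lies in $V$},\qquad g(f)=0\quad\text{otherwise}.
\]
Then $g$ is subharmonic on the dual network at the faces of $\mathcal A$ located at distance more than $10$ from $\partial\mathcal A$. Indeed, suppose that $f$ lies in $V$ and, say, $v(f)>y$. If a neighbor $f'$ lies in $V$, then $g(f')\geq v(f')-y$. If it does not, the band between $f$ and $f'$ meets a side of $V$. Then $v(f')<y$, and the same inequality holds. The claim follows because $v$ is harmonic.

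We next show that $g$ is not too small in the middle of $\mathcal A$. Choose a point on a side of $V$, within distance $10$ of $\partial B_{2.5R}$, whose image is regular. It lies inside a band. Follow the vertical curve through this point in the direction that enters $V$. Along it, $\Im F$ moves monotonically away from $y$, so the curve cannot meet the sides of $V$ again. We follow it until it is at distance $R/10$ from its starting point, and then up to a face disc. By Proposition~\ref{pr:cont}, this face satisfies $g\geq e^{-C_0K}$.

Let $\rho=\max(C'R/q,C')$, with $C'$ large, and let $k_*=\lfloor R/(10\rho)\rfloor$. For $k\leq k_*$, put
\[
\mathcal A_k=\bigl\{z:\ \bigl||z|-2.5R\bigr|\leq0.2R+k\rho\bigr\},\qquad G_k=\max_{\mathcal A_k}g .
\]
We have just seen that $G_0\geq e^{-C_0K}$, while $G_{k_*}\leq2A$.

Let $0\leq k<k_*$. By the maximum principle, $G_k$ is attained within distance $10$ of $\partial\mathcal A_k$. The disc of radius $\rho$ around such a point lies in $\mathcal A_{k+1}\setminus\mathcal A_{k-3}$. By Lemma~\ref{le:ell}(i), there is $\varepsilon=\varepsilon(\Lambda)>0$ such that $G_{k+1}\geq2G_k$ whenever this last set contains at most $\varepsilon\rho^2$ faces of $V$. Each face belongs to at most four of these sets. The number of exceptional indices is therefore at most $CR^2/(q\varepsilon\rho^2)$, which is at most $R/(40\rho)$ if $C'$ is large.

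Since $q$ and $R$ are large, we have $k_*\geq R/(20\rho)$. Hence $2^{R/(40\rho)}e^{-C_0K}\leq2A$, which gives $\min(q,R)\leq CK$. For $C_*$ large, this forces $q\leq CK$.
\end{proof}

\subsection{Additivity}
Let $Q\subset\C$ be an open square with sides parallel to the axes. A \emph{cluster} over $Q$ is a connected component $\Omega$ of $F^{-1}(Q)\cap B_{3R}$. Its \emph{valence} is
\[
p(\Omega)=\max_{w\in Q\text{ regular}}\#\{z\in\Omega\cap B_{2R}:\ F(z)=w\}.
\]
The next estimate holds at every scale of the $w$-plane, and the constant $K$ is paid only once.

\begin{proposition}\label{pr:add}
Consider a family of squares whose projections on the imaginary axis are pairwise disjoint. If $\Omega_1,\dots,\Omega_n$ are distinct clusters over squares of this family, then
\[
\sum_{i=1}^np(\Omega_i)\leq2n+CK .
\]
\end{proposition}

\begin{proof}
We may assume that all valences are positive and that their sum $P$ is at least $2$. For each $i$, choose a regular point $w_i$ attaining $p(\Omega_i)$. From each of its preimages in $\Omega_i\cap B_{2R}$, follow the horizontal curve in the direction of increasing $\Re F$ until it first hits $\partial B_{3R}$. We call the resulting arc a \emph{ray} with label $i$. Two rays with the same label are disjoint. Otherwise one would pass through the starting point of the other, contradicting the strict monotonicity of $\Re F$ inside bands.

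Let $Y_i$ be the union of $\Omega_i$ and its rays. These sets are path connected, and we claim that they are pairwise disjoint. For clusters over different squares, this holds because the values of $\Im F$ are different. Now let $\Omega_i$ and $\Omega_j$ lie over the same square $Q$. Since $\Re F$ is monotone, the part of a ray of label $i$ that is mapped into $Q$ is an initial arc. Apart from a possible endpoint on $\partial B_{3R}$, it lies in $\Omega_i$. So the ray does not meet $\Omega_j$. It cannot meet a ray of label $j$ either, since one of the two would then contain the starting point of the other.

Read the labels of the $P$ endpoints cyclically along $\partial B_{3R}$. Two disjoint paths in a closed disc cannot join interlaced boundary points, so no pattern $i,j,i,j$ with $i\neq j$ occurs. In a cyclic word with this property and $n$ distinct labels, the label changes at most $2n-2$ times. This follows by induction, because some label occupies a single block, and deleting this block removes at most two changes. Thus at least $P-2n$ pairs of consecutive rays have the same label, and hence the same height.

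Keep only the part of each ray that follows its last visit to $\partial B_{2R}$. These arcs cut $\mathcal A$ into channels, of which at least $P-2n$ are balanced. Proposition~\ref{pr:chan} gives $P-2n\leq CK$.
\end{proof}

\section{Local doubling and sublevel sets}\label{sec:proof}

We now convert Proposition~\ref{pr:add} into a bound for the local doubling of $u$. We then sum this bound over scales, and conclude by a porosity argument.

\subsection{A square sum estimate}
Put $m(x,r)=-\log M(x,r)\in[0,\infty]$ and $a=3+\log A$. We say that a compact interval $I$ is \emph{crossed at $(x,r)$} if
\[
m(x,2r)+a\leq\min I\qquad\text{and}\qquad\max I\leq m(x,r)-a .
\]

\begin{proposition}\label{pr:square}
There exists $D\geq1$, depending only on $\Lambda$, with the following property. Let $D\leq r\leq R/8$, and let $x_i\in\V\cap B_R$ be vertices at mutual distances larger than $8r$. Let $I_i$ be intervals of length at least $D$, crossed at $(x_i,r)$, and all contained in one interval of length $L$. Then
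\[
\sum_i|I_i|\min(|I_i|,r)\leq CKL .
\]
\end{proposition}

\begin{proof}
We first work with one vertex $x=x_i$ and its interval $I=I_i$. Let $f$ be a face adjacent to $x$, let $w_x=iv(f)$, and put $\psi(w)=-\log|w-w_x|$. By Lemma~\ref{le:ell}(iii), we have $\psi\circ F\geq\max I+3$ on $B(x,r/2)$. On an ascending set from a vertex of $B(x,2r)$ where $|u|=M(x,2r)$, we have $\psi\circ F<\min I$.

For $t<\max I+3$, let $U(t)$ be the component of $\{\psi\circ F>t\}\cap B_{3R}$ containing $B(x,r/2)$. These sets decrease as $t$ increases. For an edge $e$, put
\[
t_e=\sup\{t:\ \text{the band of $e$ meets }U(t)\},\qquad I_e=I\cap(-\infty,t_e].
\]

Let $\Gamma$ consist of a circle centered at $x$, with radius uniform in $(2.2r,2.8r)$, and of the horizontal segment going to the right from $x+(0,s)$ to $\partial B(x,2.8r)$, with $s$ uniform in $(0,r/4)$. This probe contains a path from $B(x,r/2)$ to the ascending set. Given $t\in I$, the first point of this path where $\psi\circ F=t$ belongs to $U(t')$ for all $t'<t$. By Lemma~\ref{le:top}(i), there is an edge $e$ near $\Gamma$ with $t\in\psi(S_e)$ and $t\leq t_e$. Lemma~\ref{le:probe} thus gives
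\begin{equation}\label{eq:low}
c\,|I|\min(|I|,r)\leq\sum_e\mu_e(I_e),
\end{equation}
where all the bands involved lie in $B(x,3r)\subset B_{2R}$.

We split the right-hand side according to the levels $n\leq\psi\leq n+1$, $n\in\Z$. Let $\mathcal I$ be the set of $n$ such that $[n,n+1]$ meets $I^+$, so that $\#\mathcal I\leq|I|+4$. For $n\in\mathcal I$, put $s_n=2e^{2-n}$ and consider the squares
\[
Q_{n,k}=(-s_n,s_n)\times\bigl((k-1)s_n,(k+1)s_n\bigr),\qquad k\in\Z .
\]
One of them, say $Q$, contains the disc $\{\psi>n-2\}$. Let $\Omega(x,n)$ be the cluster over $Q$ that contains $U(n-2)$.

Suppose that the levels $[n,n+1]$ contribute to $\mu_e(I_e)$. Then $n\leq t_e+1$, so the band of $e$ meets $U(n-2)$. The part of this band mapped into $Q$ is connected, so it lies in $\Omega(x,n)$. Moreover $|w-w_x|^{-2}\leq C/|Q|$ on these levels. It follows that
\begin{equation}\label{eq:up}
\sum_e\mu_e(I_e)\leq C\sum_{n\in\mathcal I}\frac1{|Q|}\int_Q\#\{z\in\Omega(x,n)\cap B(x,3r):\ F(z)=w\}\,\dd A(w).
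\end{equation}

We now sum over $i$, writing $\mathcal I_i$ for the set associated with $I_i$. Fix $n$. The discs $B(x_i,3r)$ are disjoint, so the corresponding terms of \eqref{eq:up} add up to at most $C\sum p(\Omega)$, where $\Omega$ runs over the distinct clusters among the $\Omega(x_i,n)$. We apply Proposition~\ref{pr:add} to the squares $Q_{n,k}$ with $k$ even, and then with $k$ odd. This bounds the last sum by $CK+2\#\{i:n\in\mathcal I_i\}$. At most $L+4$ values of $n$ occur. Together with \eqref{eq:low}, we obtain
\[
\sum_i|I_i|\min(|I_i|,r)\leq CK(L+4)+C\sum_i(|I_i|+4).
\]
If $D$ is large, the last term is absorbed by the left-hand side.
\end{proof}

Let $r_j=2^{-j}R$. We record two consequences.

\begin{lemma}\label{le:depth}
For all $x\in\V\cap B_R$ and $j\geq2$ with $r_j\geq CK$, we have $m(x,r_j)\leq CKj$.
\end{lemma}

\begin{proof}
Proposition~\ref{pr:cont}, applied to $Y=B(x,R/8)$, and Lemma~\ref{le:ell}(iii) give $m(x,r_2)\leq CK$. Next, apply Proposition~\ref{pr:square} to a single interval $I$ of length at least $D$, with $L=|I|$. It gives $\min(|I|,r)\leq CK$. If $r/K$ is large, every interval crossed at $(x,r)$ therefore has length at most $CK$. Hence $m(x,r)\leq m(x,2r)+CK$, and we conclude by induction.
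\end{proof}

Given $L\geq K$, define the truncated local doubling
\[
d_j(x)=\min\bigl(L,m(x,r_{j+1})\bigr)-\min\bigl(L,m(x,r_j)\bigr)\geq0 .
\]
Put $D_0=2D+4a$, and let $d_j^*=d_j\mathbf 1_{\{d_j\geq D_0\}}$.

\begin{lemma}\label{le:mean}
For all $j\geq2$ with $r_{j+1}\geq D$,
\[
\sum_{x\in\V\cap B_R}d_j^*(x)\leq C2^{-j}LR^2,\qquad\#\{x\in\V\cap B_R:\ d_j^*(x)>0\}\leq C4^{-j}L^2R^2 .
\]
\end{lemma}

\begin{proof}
Let $r=r_{j+1}$. If $d_j^*(x)>0$, then some interval contained in $[0,L]$, of length $d_j(x)-2a\geq d_j(x)/2$, is crossed at $(x,r)$. A greedy coloring splits $\V\cap B_R$ into at most $Cr^2$ classes, each with mutual distances larger than $8r$. Applying Proposition~\ref{pr:square} to each class, we find
\[
\sum_xd_j^*(x)\min\bigl(d_j^*(x),r\bigr)\leq Cr^2KL .
\]
The second estimate follows, since $K\leq L$. For the first one, the terms with $d_j^*>r$ add up to at most $CrKL$. By the Cauchy--Schwarz inequality, the other terms add up to at most $CRr\sqrt{KL}$. Both bounds are at most $CRrL$, since $K\leq\min(L,R)$.
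\end{proof}

\subsection{Proof of the main results}
Let $Z(t)$ denote the set counted in Theorem~\ref{th:remez}.

\begin{proof}[Proof of Theorem~\ref{th:remez}]
We show that, for suitable constants $C_1$ and $C_2$ and every integer $k\geq2$,
\begin{equation}\label{eq:goal}
R\geq C_2K8^k\quad\Longrightarrow\quad\#Z(L)\leq C2^{-ck}R^2,\qquad\text{where }L=C_1Kk .
\end{equation}
This implies the theorem. Indeed, take for $k$ the integer part of the smaller of $t/(C_1K)$ and $\log_8(R/(C_2K))$. If $k\geq2$, we use \eqref{eq:goal} and $Z(t)\subset Z(L)$. Otherwise, the trivial bound $\#Z(t)\leq CR^2$ suffices.

We take $C_1\geq1$ and $C_2\geq C_*$. If the second condition in \eqref{eq:stand} fails, then $u$ has constant sign on $B_{2R}$ and $|u|>M(2R)/2>e^{-K}$ there. In that case $Z(L)$ is empty. We may thus assume \eqref{eq:stand}. Put
\[
j_1=k+\lceil\log_2L\rceil,\qquad j_2=j_1+k .
\]
We have $r_k\geq C_2K$ and $r_{j_2}\geq C_2/(2C_1)$. Choosing $C_2$ large after $C_1$, we can apply the preceding lemmas at all scales used below.

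Call a vertex $x\in B_R$ \emph{good} if
\[
\sum_{k\leq j<j_2}d_j^*(x)\leq\frac L4\qquad\text{and}\qquad d_j^*(x)=0\quad\text{for }j_1\leq j<j_2 .
\]
By Lemma~\ref{le:mean} and Markov's inequality, the number of vertices of $B_R$ that are not good is at most
\begin{equation}\label{eq:bad}
C2^{-k}R^2+C4^{-j_1}L^2R^2\leq C2^{-k}R^2 .
\end{equation}
If $x$ is good, Lemma~\ref{le:depth} gives
\[
\min\bigl(L,m(x,r_{j_2})\bigr)\leq CKk+\frac L4+D_0\,(k+1+\log_2L)\leq\frac L2,
\]
provided that $C_1$ is large. The truncation at $L$ is therefore inactive, and
\begin{equation}\label{eq:good}
M(x,r_{j+1})\geq e^{-L/2},\qquad M(x,r_j)\leq e^{D_0}M(x,r_{j+1})\qquad(j_1\leq j<j_2).
\end{equation}

Let $Z'$ be the set of good vertices of $Z(L)$. Fix $x\in Z'$ and $j_1\leq j<j_2$, and choose a vertex $y\in B(x,r_{j+1})$ with $|u(y)|=M(x,r_{j+1})$. We apply Lemma~\ref{le:ell}(ii) in $B(y,r_{j+1})\subset B(x,r_j)$ and use \eqref{eq:good}. This gives $c_1=c_1(\Lambda)\in(0,1/6)$ such that
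\[
|u-u(y)|\leq\tfrac12|u(y)|\quad\text{on }\V\cap B(y,3c_1r_j).
\]
On this disc, $u$ has constant sign and $|u|\geq\frac12e^{-L/2}>e^{-L}$. Since $c_1r_j\geq1$ for $C_2$ large, the disc $B(y,2c_1r_j)$ contains no vertex of $Z(L)$. Hence $B(y,c_1r_j)$ is contained in $B(x,r_j)$ and lies at distance at least $c_1r_j$ from $Z'$.

Let $W_j=\bigcup_{x\in Z'}B(x,r_j)$, and fix an integer $b$ with $2^{-b}\leq c_1$. Take a maximal $2r_j$-separated subset of $Z'$. The discs $B(y,c_1r_j)$ associated with its points are disjoint and lie in $W_j\setminus W_{j+b}$. The discs of radius $3r_j$ around these same points of $Z'$ cover $W_j$. Comparing areas, we obtain
\[
|W_{j+b}|\leq\bigl(1-c_1^2/9\bigr)|W_j|\qquad(j_1\leq j<j_2).
\]
Since $|W_{j_1}|\leq CR^2$ and $r_{j_2}\geq1$, it follows that $\#Z'\leq C|W_{j_2}|\leq C2^{-ck}R^2$. Together with \eqref{eq:bad}, this proves \eqref{eq:goal}.
\end{proof}

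\begin{proof}[Proof of Theorem~\ref{th:prop}]
We may assume that $M(2R)>0$. Let $t=\log\bigl(M(4R)/\max_E|u|\bigr)\in[0,\infty]$. Theorem~\ref{th:remez} gives
\[
\delta\leq Ce^{-ct/K}+C(K/N)^\beta .
\]
Put $\gamma=1/\beta$. If $K\leq c\delta^\gamma N$ with $c$ small, the last term is at most $\delta/2$. Then $t\leq CK\log(2/\delta)$, which is \eqref{eq:remez}. In all cases we have $K\geq\min(\alpha t,c\delta^\gamma N)$, with $\alpha$ as in \eqref{eq:prop}. Since $M(2R)=e^{1-K}M(4R)$, this proves \eqref{eq:prop}.
\end{proof}

\section{Examples and optimality}\label{sec:ex}

All examples below are on $\Z^2$ with unit conductances, so that $N$ is comparable to $R$.

\subsection{The exponential remainder}
Let $R\geq4$ and $n=\lfloor2R\rfloor-1$. On the rows $x_2=0$ and $x_2=-1$, let $u$ be equal to $1$ at $(n,0)$ and to $0$ elsewhere. Equation \eqref{eq:H} extends $u$ row by row to a harmonic function on $\Z^2$. By induction, $|u(x)|\leq7^{|x_2|}$, and $u(x)=0$ whenever $|x_1-n|>|x_2|$. Thus
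\[
M(R)=0,\qquad M(2R)\geq1\geq7^{-4R}M(4R).
\]
The remainder in \eqref{eq:prop} therefore cannot decay faster than exponentially in $N$. Likewise, \eqref{eq:remez} fails for some functions with $K\leq CN$, even when $E=\V\cap B_R$.

\subsection{The mesh term}
Let $q$ be an integer with $2\leq q\leq R$, and let
\[
u(x)=\sin(\pi x_1/q)\cosh(\lambda x_2),\qquad\cosh\lambda=2-\cos(\pi/q),\quad\lambda>0.
\]
This function is harmonic, and $\lambda\leq\pi/q$, so $K\leq CR/q$. It vanishes at no fewer than $cR^2/q$ vertices of $B_R$. Hence the term $(K/N)^\beta$ in Theorem~\ref{th:remez} cannot be removed, and necessarily $\beta\leq1$. The same example shows that the exponential rate in \eqref{eq:prop} must tend to zero with $\delta$.

\subsection{The H\"older exponent}
For $k\geq1$, let $u$ be a discrete harmonic polynomial with leading term $\Re(x_1+ix_2)^k$. Fix a small $\delta>0$ and let $E=\V\cap B_{2\sqrt\delta R}$, so that $\#E\geq\delta N^2$ for large $R$. As $R\to\infty$,
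\[
\frac{M(2R)}{M(4R)}\to2^{-k},\qquad\frac{\max_E|u|}{M(4R)}\to\Bigl(\frac{\sqrt\delta}2\Bigr)^k .
\]
Letting $R\to\infty$ and then $k\to\infty$ in \eqref{eq:prop} forces $\alpha\leq\log2/\log(2/\sqrt\delta)$. The order of $\alpha$ is therefore optimal, and so is the linear dependence on $K$ of the exponent in \eqref{eq:remez}.

\end{document}
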